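\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathscr{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator*{\avg}{avg}

\title{Uniqueness of the Gibbs measure and of the infinite tree\\ in random forests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

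\begin{abstract}
The \emph{arboreal gas} is the random spanning forest obtained by giving each acyclic set of edges a weight of $\beta$ per edge. Halberstam and Hutchcroft proved that its translation-invariant Gibbs measures on $\Z^3$ and $\Z^4$ have at most one infinite tree. We remove the hypothesis of translation invariance, for every $\beta$. We do this by proving that the model has exactly one Gibbs measure on $\Z^d$ for all $d\geq2$ and $0<\beta<\infty$, so that its infinite-volume limit exists and does not depend on the boundary conditions. We also show that a large box or torus contains at most one giant tree, in every dimension. The proof has two parts. First, we express ratios of forest partition functions as hitting probabilities of a Markov chain on sets of vertices, which yields gluing inequalities of Kozma--Nitzan type. Second, we combine these inequalities with the reflection symmetries of the lattice to show that percolation under wired boundary conditions forces long-range order under all boundary conditions.
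\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a finite graph and let $\beta>0$. The \textbf{$\beta$-arboreal gas} on $G$ is the random spanning forest $F$ with law
\[
\pr(F=\omega)=\frac{\beta^{|\omega|}}{Z},
\]
where $\omega$ ranges over the acyclic sets of edges of $G$ and $Z$ is a normalising constant. It is a $q\to0$ limit of the random cluster model, and on a connected graph it tends to the uniform spanning tree as $\beta\to\infty$. The infinite-volume theories of the uniform spanning tree and of the $q\geq1$ random cluster model both rest on monotonicity in the boundary conditions. For the arboreal gas such monotonicity is tied to the conjecture that distinct edges are negatively correlated \cite{GW}. This conjecture is open, although the case of two edges with a common endpoint was recently settled by Purbhoo \cite{Pu} and by Bencs, Borb\'enyi and Csikv\'ari \cite{BBC}.

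We use the notion of Gibbs measure introduced in \cite{HH}. If $H$ is a finite subgraph of $\Z^d$, let $\partial H$ be the set of vertices of $H$ that lie on a lattice edge not in $H$. A \textbf{boundary condition} is an equivalence relation $\phi$ on $\partial H$. The corresponding measure is the arboreal gas on the quotient $H/\phi$, in which loops and double edges count as cycles. A \textbf{Gibbs measure} is any weak limit of such measures, with possibly random boundary conditions, along a sequence of subgraphs exhausting $\Z^d$.

Bauerschmidt, Crawford, Helmuth and Swan \cite{BCHS} showed that the model does not percolate on $\Z^2$. Bauerschmidt, Crawford and Helmuth \cite{BCH} showed that for $d\geq3$ and large $\beta$, limits of the model on tori do contain infinite trees. The number of these trees was studied by Halberstam and Hutchcroft \cite[Theorem 1.1]{HH}, who proved that for $d\in\{3,4\}$ and $\beta>0$, every \emph{translation-invariant} Gibbs measure has at most one infinite tree almost surely. This matches Pemantle's theorem for the uniform spanning tree \cite{Pe}. Invariance is essential to both halves of their proof, one of which is a Burton--Keane argument and the other a mass-transport argument. Their theorem therefore does not apply as it stands even to limits of boxes with free boundary conditions, and they leave open whether such limits exist and whether there can be several Gibbs measures. More recently, it was shown in \cite{BBC} that the free energy is continuous under local convergence of graphs, and \c{C}i\c{c}eksiz and Ravichandran \cite[Theorem 6.6]{CR} gave a conditional proof of Gibbs uniqueness in two dimensions.

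Our first result is that no invariance is needed.

\begin{theorem}\label{thm:trees}
Let $d\in\{3,4\}$ and $\beta>0$. Under every $\beta$-arboreal gas Gibbs measure on $\Z^d$ there is almost surely at most one infinite tree.
\end{theorem}

We deduce this from the theorem of \cite{HH} and the following statement, which is the main result of the paper.

\begin{theorem}\label{thm:gibbs}
For every $d\geq2$ and $0<\beta<\infty$, there is exactly one $\beta$-arboreal gas Gibbs measure on $\Z^d$.
\end{theorem}

Write $\mu_\beta$ for this measure. Let $\Lambda_n=\{-n,\ldots,n\}^d$, and let $\theta_n$ be the probability that the origin is connected to $\partial\Lambda_n$ in $\Lambda_n$ with \textbf{wired} boundary conditions, that is, with all of $\partial\Lambda_n$ identified. We will see that $\theta_n$ decreases to a limit $\theta=\theta(d,\beta)$, and that $\theta$ is the $\mu_\beta$-probability that the origin lies in an infinite tree.

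\begin{corollary}\label{cor:main}
Let $d\in\{3,4\}$ and $\beta>0$. The arboreal gas converges weakly to $\mu_\beta$ along every exhaustion of $\Z^d$ and with every choice of boundary conditions. If $\theta=0$ then $\mu_\beta$ almost surely has no infinite tree. If $\theta>0$, as is the case for all large $\beta$, then it almost surely has exactly one, and this tree is one-ended.
\end{corollary}

The proof also gives a finite-volume form of Theorem~\ref{thm:trees}, with no restriction on the dimension.

\begin{theorem}\label{thm:giant}
Let $d\geq2$ and $\beta>0$. Consider the arboreal gas on the $d$-dimensional torus of side $N$, or on $\Lambda_N/\phi_N$ for arbitrary boundary conditions $\phi_N$. As $N\to\infty$, the proportion of lattice vertices in the largest tree tends in probability to $\theta$, and the proportion in the second largest tends in probability to $0$.
\end{theorem}

\begin{remark}
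Theorem~\ref{thm:gibbs} assumes nothing about the nature of the phase transition, and holds in particular at any critical point. We do not prove that $\theta$ is monotone or continuous in $\beta$, and we do not determine the number of infinite trees of $\mu_\beta$ when $d\geq5$. Theorem~\ref{thm:giant} does not bear on the latter question, since distinct trees of the infinite-volume limit may be pieces of the same giant tree.
\end{remark}

\noindent\textbf{About the proof.} The results of \cite{HH} describe an arbitrary Gibbs measure on average over translations. Such information cannot detect a defect of density zero, such as an interface between two half-spaces that carry different infinite trees. The two parts of our argument are designed to rule such defects out.

\medskip

\noindent\textbf{Avalanches and gluing.} Section~\ref{sec:finite} concerns arbitrary finite weighted graphs. We construct a Markov chain on sets of vertices, the \emph{avalanche}, whose hitting probabilities are ratios of forest partition functions. Its Markov property gives, for any vertices $x,y$ and any nonempty set $B$,
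\begin{equation}\label{eq:introglue}
\pr(x\con y)\;\geq\;\pr\bigl(x\con B\text{ when $B$ is wired}\bigr)\,\min_{b\in B}\pr(b\con y).
\end{equation}
This is an analogue of the inequality that Kozma and Nitzan \cite{KN} conjectured for Bernoulli percolation; see \cite{Go} for an account of its recent proof in that setting. What makes \eqref{eq:introglue} useful here is that its first factor is \emph{wired}. When $B$ surrounds $x$, this factor does not depend on the boundary conditions.

The avalanche is modelled on Wilson's cycle popping \cite{Wi}. The identity behind it is the usual recursion for a hard-core gas with negative activities \cite{SS}, here applied to the fermionic representation of forests from \cite{CJSSS}; a polymer representation with negative activities is also central to \cite{BBC}. One further input comes from a stable polynomial due to Purbhoo \cite{Pu}. We include proofs of everything we need from these sources.

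\medskip

\noindent\textbf{Long-range order by reflection.} In Section~\ref{sec:order} we suppose that $\theta>0$. By \cite{HH}, most boxes of a fixed large size then have a single dominant tree, and we must show that distant boxes have the same one. We attach an auxiliary vertex to each of two boxes that are mirror images of one another. By symmetry, these two vertices send the same flux to each point of the mirror. If the points of the mirror have a fixed positive probability of belonging to the dominant tree of the first box, then gluing shows that the two dominant trees agree with probability close to \emph{one}. This gain lets us enlarge the ordered region indefinitely without accumulating errors. The use of quarter-faces, and of local uniqueness together with gluing, follows the tradition of \cite{GM,KN}. Section~\ref{sec:proofs} deduces the theorems.

\section{Avalanches and gluing inequalities}\label{sec:finite}

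\subsection{Definitions}

\noindent\textbf{Networks.} A \textbf{network} $G$ is a finite set $V$ with symmetric weights $W_{xy}\geq0$ satisfying $W_{xx}=0$. Its edges are the pairs of positive weight. The weight $W(\cdot)$ of a forest or a path is the product of the weights of its edges, and $\pr$ denotes the law of a spanning forest $F$ chosen with probability proportional to its weight. A multigraph is regarded as a network by discarding loops and adding the weights of parallel edges. We write $T(x)$ for the vertex set of the tree containing $x$, and put $m_x=1+\sum_yW_{xy}$. We omit the braces around singletons.

A forest \textbf{separates} $S\subseteq V$ if no tree contains two vertices of $S$. Let $Z(S)>0$ be the total weight of such forests. Thus $Z(S)$ is decreasing in $S$, and $Z(\emptyset)=Z(x)=Z$ is the partition function. Conditioning on separating $S$ is the same as identifying $S$ to a single vertex. We will use two elementary observations.

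\medskip

\noindent\textbf{Path deletion.} Let $\gamma$ be a self-avoiding path with exactly one vertex in $S$. Deleting the edges of $\gamma$ is a bijection from the forests that contain $\gamma$ and separate $S$ to the forests that separate $S\cup\gamma$.

\medskip

\noindent\textbf{Screening.} Let $U$ and $B$ be disjoint, and suppose that every edge leaving $U$ ends in $B$. Then $B$ becomes a cut vertex when it is identified. Hence, given that $F$ separates $B$, the law of $F$ on the edges that touch $U$ is determined by the weights of those edges, and is unchanged if vertices outside $U$ are added to $B$. In particular the same is true of $Z(B\cup S)/Z(B)$ for $S\subseteq U$.

\subsection{The avalanche}

A \textbf{piece} at $x$ is an object of one of two kinds. A \emph{dimer} is an edge $\{x,y\}$, and has weight $W_{xy}$. A \emph{circuit} is a self-avoiding path from $x$ to a neighbour $y$ of $x$, and its weight is the weight of the path times $W_{yx}$. The path may consist of a single edge. We write $W(P)$ for the weight of a piece $P$, and also write $P$ for its vertex set.

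\begin{lemma}\label{lem:pop}
For every $x\in S\subseteq V$,
\begin{equation}\label{eq:pop}
m_xZ(S)=Z(S\setminus x)+\sum_{P}W(P)Z(S\cup P),
\end{equation}
where the sum is over the pieces at $x$ with $P\cap S=\{x\}$. More generally, fix $B\subseteq V$ and let $N(S)$ be the weight of the forests that separate $S$ and have no tree meeting both $S$ and $B$. If $S\cap B=\emptyset$, then \eqref{eq:pop} holds with $N$ in place of $Z$ and $\leq$ in place of $=$.
\end{lemma}

\begin{proof}
Note that $N=Z$ when $B=\emptyset$. The quantity $(m_x-1)N(S)$ is the sum of $W_{xy}W(F)$ over the pairs $(F,y)$ in which $F$ is counted by $N(S)$ and $y$ is a neighbour of $x$. We divide these pairs into three classes.

If $y\in T(x)$, the path in $F$ from $x$ to $y$ is a circuit at $x$. By path deletion, these pairs contribute $\sum W(P)N(S\cup P)$, summed over circuits. If $T(y)$ avoids $S\cup B$, then $F$ is counted by $N(S\cup y)$, and these pairs contribute the corresponding sum over dimers.

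In the remaining case $T(y)$ differs from $T(x)$ and meets $(S\setminus x)\cup B$. The forest obtained by adding the edge $xy$ is counted by $N(S\setminus x)$. In it, $x$ is connected to $(S\setminus x)\cup B$, and every connecting path begins with the edge $xy$, so the new forest determines $(F,y)$. The forests counted by $N(S\setminus x)$ in which $x$ has no such connection are exactly those counted by $N(S)$. The third class therefore contributes at most $N(S\setminus x)-N(S)$. If $B=\emptyset$ there is equality, since in a forest separating $S\setminus x$ there is at most one path from $x$ to $S\setminus x$, and we may delete its first edge.
\end{proof}

In particular,
\begin{equation}\label{eq:energy}
Z(S\setminus x)/m_x\leq Z(S)\leq Z(S\setminus x).
\end{equation}

Fix $O\subseteq V$. The \textbf{avalanche frozen on $O$} is a process $(S_t)$ of subsets of $V\setminus O$. In state $S\neq\emptyset$, we select a vertex $x\in S$ by any rule, which may depend on the past. The process then moves
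\[
\text{to $S\setminus x$ with probability }\frac{Z(O\cup S\setminus x)}{m_xZ(O\cup S)},\qquad
\text{to $S\cup P$ with probability }\frac{W(P)Z(O\cup S\cup P)}{m_xZ(O\cup S)},
\]
where $P$ ranges over the pieces at $x$ that meet $O\cup S$ only in $x$. These probabilities sum to one by \eqref{eq:pop}. The process stops on reaching $\emptyset$. It does so almost surely, since each step removes a vertex with probability at least $1/\max_xm_x$.

For $S,B\subseteq V\setminus O$, define
\[
\kappa_O(S,B)=1-\frac{Z(O\cup S\cup B)\,Z(O)}{Z(O\cup S)\,Z(O\cup B)}\quad\text{if }S\cap B=\emptyset,
\]
and $\kappa_O(S,B)=1$ otherwise. We write $\kappa=\kappa_\emptyset$. Then $\kappa(x,y)=\pr(x\con y)$, and $\kappa(x,B)$ is the probability that $x$ is connected to $B$ when $B$ is wired.

\begin{proposition}\label{prop:hit}
For every selection rule, the avalanche frozen on $O$ and started at $S$ meets $B$ at some time with probability $\kappa_O(S,B)$. Moreover,
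\begin{equation}\label{eq:lower}
\pr(x\con B)\geq\kappa(x,B).
\end{equation}
\end{proposition}

\begin{proof}
Stop the avalanche when it first meets $B$. By \eqref{eq:pop} applied to the set $O\cup S_t\cup B$, the process
\[
\one(S_t\cap B=\emptyset)\,\frac{Z(O\cup S_t\cup B)}{Z(O\cup S_t)}
\]
is a bounded martingale. Its final value is $0$ if $B$ is met and $Z(O\cup B)/Z(O)$ otherwise, which gives the first claim. For the second, take $O=\emptyset$ and $S_0=\{x\}$. By Lemma~\ref{lem:pop}, $N(S_t)/Z(S_t)$ is a bounded submartingale. It starts at $\pr(x\ncon B)$, and its final value is the indicator that $B$ is not met.
\end{proof}

The function $\kappa_O$ is symmetric by definition. Being a hitting probability, it is increasing and subadditive in its second argument, and hence in both. Its nonnegativity says that
\begin{equation}\label{eq:submod}
\frac{Z(O'\cup B)}{Z(O')}\leq\frac{Z(O\cup B)}{Z(O)}\qquad\text{if $O\subseteq O'$ and $B\cap O'=\emptyset$.}
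\end{equation}
This is a form of the negative correlation of adjacent edges proved in \cite{BBC,Pu}. Applying Proposition~\ref{prop:hit} afresh at the first time that $B$ is met, we obtain the \textbf{gluing inequality}
\begin{equation}\label{eq:glue}
\kappa_O(S,B')\geq\kappa_O(S,B)\,\min_{b\in B}\kappa_O(b,B'),
\end{equation}
of which \eqref{eq:introglue} is a special case.

\subsection{Conductances}

For a nonempty set $B$ not containing $x$, the \textbf{conductance} from $x$ to $B$ is
\[
\C(x,B)=\frac{Z(B)}{Z(B\cup x)}-1=\frac{\kappa(x,B)}{1-\kappa(x,B)}.
\]
It is increasing in $B$, and $\C(x,y)=\C(y,x)$. The \textbf{flux} from $x$ to a point $b\in B$ is
\[
J_B(x,b)=\sum_\gamma W(\gamma)\frac{Z(B\cup\gamma)}{Z(B\cup x)},
\]
summed over the self-avoiding paths from $x$ to $b$ that meet $B$ only at $b$. Path deletion gives $\C(x,B)=\sum_{b\in B}J_B(x,b)$. Enlarging $B$ removes terms from the sum defining the flux, and decreases the remaining terms by \eqref{eq:submod}. Hence
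\begin{equation}\label{eq:flux}
\C(x,B)\geq\sum_{b\in B}J_{B^+}(x,b)\qquad\text{whenever }B\subseteq B^+\subseteq V\setminus x.
\end{equation}

We will need a version of \eqref{eq:glue} that produces large conductances. It relies on the following sharpening of \eqref{eq:submod} for three points.

\begin{lemma}\label{lem:three}
For distinct vertices $o,a,b$,
\[
\pr(a\ncon o)\,\pr(b\ncon o)-\pr(F\text{ separates }\{o,a,b\})\geq\pr(a\con b\ncon o)^2.
\]
\end{lemma}

\begin{proof}
A polynomial is \emph{stable} if it is identically zero, or has no zero at which all variables have positive imaginary part. We use the following standard facts \cite{BB,Wa}. The polynomial $\det(I+\sum_iz_iv_iv_i^{\mathsf T})$ is stable for real vectors $v_i$. Stability is preserved by differentiation, by setting a variable to a real value, and by the operator $1-w\,\partial_i\partial_j$ for $w\geq0$. If $c_0+c_1z_1+c_2z_2+c_{12}z_1z_2$ is real and stable, then $c_1c_2\geq c_0c_{12}$.

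For $v\in\R^V$ and a forest $F$, let $v^F$ be the vector indexed by the trees of $F$ whose entries are the sums of $v$ over those trees. We claim that for any $v_1,\ldots,v_n\in\R^V$, the multiaffine polynomial
\[
p(z)=\sum_FW(F)\det\Bigl(I+\sum_iz_i\,v_i^F(v_i^F)^{\mathsf T}\Bigr)
\]
is stable. This is contained in \cite[Theorem 4.2 and Lemma 5.1]{Pu}; here is a short proof by induction on the number of edges. The case of no edges is the first fact above. To add an edge $xy$ of weight $w$, append the vectors $\delta_x-\delta_y$, $\delta_x$ and $\delta_y$ to the list, with new variables $s_1,s_2,s_3$. Fix a forest $F$ of the smaller network, and consider the derivatives of its determinant at $s=0$. If $x\con y$ in $F$, then $\partial_{s_1}$ and $\partial_{s_2}\partial_{s_3}$ both give zero. Otherwise $\partial_{s_1}$ gives the determinant of the matrix obtained by adding together the two rows, and the two columns, indexed by $T(x)$ and $T(y)$. This is the matrix of $F\cup\{xy\}$ with an extra $1$ in the diagonal entry of the merged tree, and $\partial_{s_2}\partial_{s_3}$ gives the cofactor of that entry. So $\partial_{s_1}-\partial_{s_2}\partial_{s_3}$ gives the determinant for $F\cup\{xy\}$. Also $\partial_{s_1}\partial_{s_2}\partial_{s_3}$ gives zero, since the three vectors are linearly dependent. The polynomial of the larger network is therefore obtained by applying $1-w\,\partial_{s_2}\partial_{s_3}$ and setting $s=(w,0,0)$. This proves the claim.

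Now take $v_1=\delta_a$, $v_2=\delta_b-\lambda\delta_a$ and $v_3=\delta_o$ with $\lambda\in\R$, and consider the stable polynomial $Z^{-1}\partial_{z_3}p$. Its coefficients are expected Gram determinants, namely $c_0=1$, $c_1=\pr(a\ncon o)$, $c_{12}=\pr(F\text{ separates }\{o,a,b\})$ and
\[
c_2=\pr(b\ncon o)-2\lambda\pr(a\con b\ncon o)+\lambda^2\pr(a\ncon o).
\]
The lemma is the inequality $c_1c_2\geq c_0c_{12}$ for $\lambda=\pr(a\con b\ncon o)/\pr(a\ncon o)$.
\end{proof}

\begin{proposition}\label{prop:cond}
Let $g\neq g'$ be vertices and let $B\subseteq V\setminus\{g,g'\}$ be nonempty. If $\pr(b\con g'\mid g\ncon g')\geq t\geq0$ for every $b\in B$, then
\[
\C(g,g')\bigl(1+\C(g,g')\bigr)\geq t^2\,\C(g,B).
\]
\end{proposition}

\begin{proof}
Apply \eqref{eq:pop} at $g$ to the sets $\{g\}$ and $B\cup g$, divide by $Z$ and by $Z(B\cup g)$ respectively, and subtract. This gives
\[
\C(g,B)=\sum_PW(P)\frac{Z(P)}{Z}\,\kappa_g(P\setminus g,B),
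\]
summed over all pieces at $g$. The same formula holds with $g'$ in place of $B$. Applying \eqref{eq:glue} to each term, we get $\C(g,g')\geq\C(g,B)\min_{b\in B}\kappa_g(b,g')$. By Lemma~\ref{lem:three}, for $b\in B$,
\[
\kappa_g(b,g')\geq\frac{\pr(b\con g'\ncon g)^2}{\pr(b\ncon g)\,\pr(g'\ncon g)}\geq t^2\,\pr(g'\ncon g)=\frac{t^2}{1+\C(g,g')}.\qedhere
\]
\end{proof}

\subsection{Consequences on the lattice}

From now on we fix $d\geq2$ and $\beta>0$, and put $m=1+2d\beta$. We write $\|\cdot\|$ for the $\ell^\infty$ norm and $\Lambda_n(x)=x+\Lambda_n$. A network is \textbf{standard on} $U\subseteq\Z^d$ if its vertex set contains $U$ and all lattice neighbours of $U$, and each $x\in U$ is joined with weight $\beta$ to its $2d$ lattice neighbours and to nothing else. The rest of the network is arbitrary. For example, $\Lambda_{n+2}/\phi$ is standard on $\Lambda_n$ for every $\phi$. We apply results stated around the origin to translates without comment.

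Suppose that $G$ is standard on $\Lambda_n$. By screening, $\kappa(0,\partial\Lambda_n)=\theta_n$. Pieces are connected, so an avalanche started at $0$ cannot leave $\Lambda_{n-1}$ without meeting $\partial\Lambda_n$. It follows that $\theta_n$ decreases to a limit $\theta$. Together with \eqref{eq:lower}, it also follows that
\begin{equation}\label{eq:theta}
\kappa(0,B)\leq\theta_n\leq\pr(0\con\partial\Lambda_n)\qquad\text{for every $B$ disjoint from $\Lambda_{n-1}$.}
\end{equation}

The next lemma says that an avalanche that travels far can be made to cover a whole box.

\begin{lemma}\label{lem:spread}
Let $r\geq1$ and $\eps>0$. The following holds for all sufficiently large $L$. If $G$ is standard on $\Lambda_{2L+r}$ and $S\subseteq\Lambda_L$, then there is a measure $\pi$ on $\Lambda_{2L}$, of total mass at least $\kappa(S,\partial\Lambda_{2L})-\eps$, such that
\[
\kappa(S,B)\geq\sum_y\pi(y)\,\kappa(\Lambda_r(y),B)\qquad\text{for every }B\subseteq V.
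\]
\end{lemma}

\begin{proof}
Run the avalanche from $S$, with $O=\emptyset$, in rounds. A round begins by choosing a point $y$ of the current state that lies in $\Lambda_{2L}$. As long as the state does not contain $\Lambda_r(y)$, we pick an edge $uv$ of this box with $u$ in the state and $v$ not, and select $u$. The round continues if the resulting step adds exactly $v$, and ends in failure otherwise. It ends in success when the state contains $\Lambda_r(y)$. After the first success, or once the state is disjoint from $\Lambda_{2L}$, we use an arbitrary rule.

By \eqref{eq:energy}, each step adds the desired dimer with probability at least $\beta/m^2$. Each round therefore succeeds with conditional probability at least $q=(\beta/m^2)^{|\Lambda_r|}$. Suppose that the avalanche meets $\partial\Lambda_{2L}$ and no round succeeds. Then at least $L$ different vertices of $\Lambda_{2L}$ belong to the state at some time before it first becomes disjoint from $\Lambda_{2L}$. All of them must be removed, and a failed round removes at most one vertex. So the first $L$ rounds are played and fail. This has probability at most $(1-q)^L$, which is less than $\eps$ for large $L$.

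Let $\pi(y)$ be the probability that a round succeeds and that its chosen point is $y$. The lemma follows by applying Proposition~\ref{prop:hit} at the time of success.
\end{proof}

Finally, we show that the local law of the forest is nearly wired as soon as some distant vertex is almost as easy to hit as the boundary of a box.

\begin{lemma}\label{lem:compare}
Let $E_0$ be a finite set of lattice edges whose set of endpoints $S$ lies in $\Lambda_{n-1}$. Let $G$ be standard on $\Lambda_n$, and let $g\notin\Lambda_n$ be a vertex of $G$. The total variation distance between the laws of $F\cap E_0$ in $G$ and in the wired box $\Lambda_n$ is at most
\[
3^{|E_0|}m^{|S|}\bigl(\kappa(S,\partial\Lambda_n)-\kappa(S,g)\bigr).
\]
\end{lemma}

\begin{proof}
Let $B=\partial\Lambda_n\cup g$. For $t\in[0,\infty)^{E_0}$, let $Z_t$ denote partition functions in the network obtained by multiplying the weight of each $e\in E_0$ by $t_e$. Put
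\[
\rho_t=\frac{Z_t(g\cup S)}{Z_t(g)}\qquad\text{and}\qquad\rho_t^{\mathrm w}=\frac{Z_t(B\cup S)}{Z_t(B)},
\]
and drop the subscript when every $t_e$ is $1$. By \eqref{eq:submod}, $\rho_t^{\mathrm w}\leq\rho_t$. By screening, $\rho-\rho^{\mathrm w}=\frac{Z(S)}{Z}(\kappa(S,\partial\Lambda_n)-\kappa(S,g))$, and by \eqref{eq:energy}, $\rho\geq m^{-|S|}$. Hence
\[
0\leq\lambda:=1-\rho^{\mathrm w}/\rho\leq m^{|S|}\bigl(\kappa(S,\partial\Lambda_n)-\kappa(S,g)\bigr).
\]

A forest that separates $S$ contains no edge of $E_0$, so the numerators of $\rho_t$ and $\rho_t^{\mathrm w}$ do not depend on $t$. Write $t^F=\prod_{e\in F\cap E_0}t_e$, and let $\E^{\mathrm w}$ refer to the wired box. Then $\E[t^F]=\rho/\rho_t$ and $\E^{\mathrm w}[t^F]=\rho^{\mathrm w}/\rho^{\mathrm w}_t$, so that
\[
p(t):=\E^{\mathrm w}[t^F]-(1-\lambda)\E[t^F]=\frac{\rho^{\mathrm w}}{\rho^{\mathrm w}_t}-\frac{\rho^{\mathrm w}}{\rho_t}\geq0.
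\]
The polynomial $p$ is affine in each variable and $p(1,\ldots,1)=\lambda$. Its values on $\{0,2\}^{E_0}$ are therefore nonnegative and sum to $2^{|E_0|}\lambda$. By inclusion--exclusion, the coefficient of $\prod_{e\in\omega}t_e$ has absolute value at most $2^{|E_0|-|\omega|}\lambda$. This coefficient is $\pr^{\mathrm w}(F\cap E_0=\omega)-(1-\lambda)\pr(F\cap E_0=\omega)$. Summing over $\omega\subseteq E_0$ bounds twice the total variation distance by $(3^{|E_0|}+1)\lambda$.
\end{proof}

\section{Long-range order under arbitrary boundary conditions}\label{sec:order}

Throughout this section $k\geq1$ is a parameter, and $f_x$ is the uniform probability measure on $\Lambda_k(x)$. We write $\avg$ for an average over a finite set.

\subsection{Averaging over translations}

We first recall what we need from \cite{HH}. An \textbf{augmented Gibbs measure} is the law of a pair $(F,\Phi)$, where $F$ is a spanning forest of $\Z^d$ and $\Phi$ assigns an equivalence relation $\Phi(H)$ on $\partial H$ to each finite subgraph $H$. Two properties are required.
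\begin{enumerate}
\item If $H\subseteq K$, two vertices of $\partial H$ are related in $\Phi(H)$ exactly when they are connected in $((F\cap K)\setminus E[H])/\Phi(K)$.
\item Given $F\setminus E[H]$ and $(\Phi(K))_{K\supseteq H}$, the forest $F\cap H$ is the arboreal gas on $H/\Phi(H)$.
\end{enumerate}
The law of $F$ is then a Gibbs measure \cite[Proposition 2.1]{HH}. Let $\mathcal M$ be the set of translation-invariant augmented Gibbs measures. It is nonempty and weakly compact.

\begin{theorem}[{\cite[Corollary 3.8]{HH}}]\label{thm:HH}
Under every $\Q\in\mathcal M$ the following holds almost surely, for every $H$. Two vertices of $\partial H$ are related in $\Phi(H)$ if and only if they lie in the same component of $F\setminus E[H]$, or both lie in infinite components of $F\setminus E[H]$.
\end{theorem}

Let $I$ denote the union of the infinite trees of $F$.

\begin{lemma}\label{lem:density}
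We have $\Q(0\in I)=\theta$ for every $\Q\in\mathcal M$. Moreover,
\[
\eps_n:=\sup_{\Q\in\mathcal M}\Q(0\con\partial\Lambda_n,\ 0\notin I)\xrightarrow[n\to\infty]{}0,\qquad
\sup_{\Q\in\mathcal M}\E_\Q\Bigl[(f_0(I)-\theta)^2+\sum_{T\text{ finite}}f_0(T)^2\Bigr]\xrightarrow[k\to\infty]{}0,
\]
where the sum is over the finite trees of $F$.
\end{lemma}

\begin{proof}
Condition on the information outside $H=\Lambda_{n+2}$, as in the second property above. The forest inside is the arboreal gas on a network that is standard on $\Lambda_n$. By Theorem~\ref{thm:HH}, the boundary points that are joined to infinity outside $H$, if there are any, form a single vertex of this network. So \eqref{eq:theta} shows that the conditional probability of $\{0\in I\}$ is at most $\theta_n$, and that the conditional probability of $\{0\con\partial\Lambda_n\}$ is at least $\theta_n$. Letting $n\to\infty$ gives $\Q(0\in I)=\theta$. The continuous functions $\Q\mapsto\Q(0\con\partial\Lambda_n)$ thus decrease to a constant on $\mathcal M$, and Dini's theorem gives $\eps_n\to0$.

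Suppose that $\|x-y\|>2n+2$. The conditional bound gives
\[
\Q(x,y\in I)\leq\theta_n\,\Q(y\con\partial\Lambda_n(y))\leq\theta_n(\theta+\eps_n),
\]
and the probability that $x$ and $y$ lie in the same finite tree is at most $\eps_n$. The expectation in the lemma is therefore at most $\theta_n(\theta+\eps_n)-\theta^2+\eps_n+2|\Lambda_{2n+2}|/|\Lambda_k|$. Let $k\to\infty$ and then $n\to\infty$.
\end{proof}

\emph{For the rest of this section we assume that $\theta>0$.} Let $0<\eta<\theta/2$, and consider a network whose vertex set contains the boxes under discussion. A tree $T$ of $F$ is \textbf{dominant at $x$} if
\[
|f_x(T)-\theta|\leq\eta\qquad\text{and}\qquad f_x(T')\leq\eta\ \text{ for every other tree }T'.
\]
At most one tree is dominant at $x$. Define
\[
D(x,y)=\pr(\text{no tree is dominant at both $x$ and $y$}).
\]
Then $D$ is symmetric and satisfies the triangle inequality. The quantity $D(x,x)$ is the probability that $x$ has no dominant tree, and $D(x,x)\leq D(x,y)$.

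\begin{lemma}\label{lem:average}
For every $\eta\in(0,\theta/2)$ there exists $k$ for which the following hold.
\begin{enumerate}
\item Let $v\in\Z^d$. For all sufficiently large $R$, every network that is standard on $\Lambda_{2R}$ satisfies
\[
\avg_{z\in\Lambda_R}D(z,z+v)\leq\eta.
\]
\item For every $\ell$ there exists $M$ such that, in every network that is standard on $\Lambda_{2M}$, there is a point $z\in\Lambda_M$ with
\[
D(x,y)\leq\frac{4\eta+D(x,x)+D(y,y)}{\theta}\qquad\text{for all }x,y\in\Lambda_\ell(z).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R_i\to\infty$, let $G_i$ be standard on $\Lambda_{2R_i}$, and recentre the arboreal gas on $G_i$ at an independent uniform point of $\Lambda_{R_i}$. For each finite subgraph $H$ of $\Z^d$ and all large $i$, record $F\cap H$ and the relation $\Phi(H)$ of being connected in $F\setminus E[H]$. Each record takes finitely many values, so their joint law converges along a subsequence. The two defining properties of an augmented Gibbs measure hold before the limit, and can be tested on finitely many records at a time. The limit is also translation invariant, so it belongs to $\mathcal M$. Whether two given points lie in the same tree of the forest on $G_i$ is one of the records. By Theorem~\ref{thm:HH}, the partition into trees thus converges locally to the partition whose classes are $I$ and the finite trees.

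By Lemma~\ref{lem:density}, we may choose $k$ so that under every $\Q\in\mathcal M$, the class $I$ is dominant at $0$ in this partition with probability greater than $1-\eta/2$. It is then dominant at both $0$ and $v$ with probability greater than $1-\eta$. A sequence of counterexamples to the first claim would contradict this.

For the second claim, choose $n$ with $|\Lambda_{\ell+k}|\eps_n<\eta$. Let $X_z$ be the set of $a\in\Lambda_{\ell+k}(z)$ with $a\con\partial\Lambda_n(a)$. Under every $\Q\in\mathcal M$ we have $X_0\subseteq I$ with probability greater than $1-\eta$. By the same compactness argument, if $M\geq\ell+k+n$ is large enough, then every network that is standard on $\Lambda_{2M}$ has a point $z\in\Lambda_M$ such that $X_z$ lies in a single tree with probability at least $1-\eta$. For $x\in\Lambda_\ell(z)$, let $q_x$ be the probability that $X_z$ is nonempty and lies in a tree that is dominant at $x$. By \eqref{eq:theta}, each point of $\Lambda_k(x)$ belongs to $X_z$ with probability at least $\theta$. Hence
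\[
\theta\leq\E f_x(X_z)\leq(\theta q_x+\eta)+\eta+D(x,x),
\]
where the last two terms account for the events that $X_z$ meets two trees and that $x$ has no dominant tree. The claim follows, since $D(x,y)\leq(1-q_x)+(1-q_y)$.
\end{proof}

\subsection{Hubs and reflection}

Let $h\geq1$. A \textbf{hub at $x$} is a new vertex joined to each $a\in\Lambda_k(x)$ with weight $hf_x(a)$. Write $G[x]$ for $G$ with a hub $g$ at $x$, and $G[x,y]$ for $G$ with hubs $g$ at $x$ and $g'$ at $y$. Let $\C_h(x,y)$ be the conductance from $g$ to $g'$ in $G[x,y]$. The function $D$ always refers to $G$ itself. Put
\[
\psi(u)=\frac{(1-u)(\theta h)^2}{1+2\theta h+u(\theta h)^2}\qquad(0\leq u\leq1).
\]
This function is decreasing, $\psi(u)\leq1/u$, and $\psi(0)\to\infty$ as $h\to\infty$.

\begin{lemma}\label{lem:hub}
There is a constant $C_h$, not depending on $k$, $\eta$ or $G$, such that
\[
\bigl|\C_h(x,y)-\psi(D(x,y))\bigr|\leq C_h\bigl(\eta+D(x,x)+D(y,y)\bigr).
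\]
Moreover, the restriction to $G$ of the arboreal gas on $G[x]$ is within total variation distance $C_h(\eta+D(x,x))$ of the arboreal gas on $G$.
\end{lemma}

\begin{proof}
A forest of $G[x,y]$ consists of a forest of $G$ together with some hub edges. If it separates the hubs, each tree of the forest of $G$ receives at most one hub edge. If it connects them, exactly one tree receives an edge from each hub, and every other tree receives at most one hub edge. Hence $\C_h(x,y)=\E X/\E Y$, with expectations taken in $G$, where
\[
Y=\prod_T\bigl(1+hf_x(T)+hf_y(T)\bigr),\qquad X=Y\sum_T\frac{h^2f_x(T)f_y(T)}{1+hf_x(T)+hf_y(T)}.
\]
We always have $1\leq Y\leq e^{2h}$ and $0\leq X\leq h^2e^{2h}$.

Suppose that $x$ and $y$ both have dominant trees, and let $\chi$ be the indicator that these are different. Every other tree has $f_x(T)+f_y(T)\leq2\eta$, and the sum of these numbers is $2-2\theta+O(\eta)$. So these trees contribute a factor $e^{2h(1-\theta)}+O_h(\eta)$ to $Y$. Also, the sum of $f_x(T)f_y(T)$ over the trees that are not dominant at both points is at most $2\eta$. Thus, up to errors $O_h(\eta)$,
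\[
Y=e^{2h(1-\theta)}\bigl(1+2\theta h+\chi(\theta h)^2\bigr)\qquad\text{and}\qquad X=e^{2h(1-\theta)}(1-\chi)(\theta h)^2.
\]
Taking expectations proves the first claim. For the second, the density of one law with respect to the other is proportional to $\prod_T(1+hf_x(T))$. This product lies in $[1,e^h]$, and equals $(1+\theta h)e^{h(1-\theta)}+O_h(\eta)$ when $x$ has a dominant tree.
\end{proof}

A \textbf{quarter-face} of $\Lambda_j$ is an image of $\{j\}\times\{0,\ldots,j\}^{d-1}$ under a symmetry of the cube. There are $d2^d$ of them, and they cover $\partial\Lambda_j$. The next lemma is the key step. Its hypothesis involves only a fixed lower bound $t$, while its conclusion becomes arbitrarily strong as $h$ increases.

\begin{lemma}\label{lem:reflect}
Let $h\geq1$, let $\eta$ be sufficiently small in terms of $h$, and let $k$ be as in Lemma~\ref{lem:average}. Let $j>k$, let $y=x\pm2je_i$, and suppose that $G$ is standard on $\Lambda_j(x)\cup\Lambda_j(y)$. Let $Q$ be a quarter-face of $\Lambda_j(x)$ that lies in the common face of these two cubes. If $\E f_x(T(a))\geq t>0$ for every $a\in Q$, then
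\[
\C_h(x,y)\bigl(1+\C_h(x,y)\bigr)\geq\frac{t^2(\psi(0)-1)}{72\,d\,2^d}.
\]
\end{lemma}

\begin{proof}
Work in $G[x,y]$, and let $J(a)=J_{\partial\Lambda_j(x)}(g,a)$. By screening, $J$ is determined by the cube $\Lambda_j(x)$ and its hub. It is therefore invariant under the symmetries of this cube. Reflecting in the common face, we also see that
\begin{equation}\label{eq:mirror}
J(a)=J_{\partial\Lambda_j(y)}(g',a)\qquad\text{for }a\in Q.
\end{equation}

We first bound the total flux $K=\sum_aJ(a)=\C(g,\partial\Lambda_j(x))$. It does not depend on $G$, so we may estimate it in any convenient network. By Lemma~\ref{lem:average}, a sufficiently large lattice box contains points $z$ and $z'=z+2je_1$, far from its boundary, with $D(z,z')\leq\eta$. An avalanche from the hub at $z$ must meet $\partial\Lambda_j(z)$ in order to reach the hub at $z'$. So by Lemma~\ref{lem:hub},
\[
K\geq\C_h(z,z')\geq\psi(\eta)-3C_h\eta\geq\psi(0)-1
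\]
if $\eta$ is small in terms of $h$. By symmetry, $\sum_{a\in Q}J(a)\geq(\psi(0)-1)/(d2^d)$.

Next we show that each $a\in Q$ is likely to be joined to one of the hubs. For $w\in[0,\infty)^V$, attach a new vertex $o$ to each vertex $b$ of $G$ with weight $w_b$. The partition function is $\sum_FW(F)\prod_T(1+w(T))$, summed over forests of $G$, and its logarithmic derivative in $w_a$ is the probability of $\{a\ncon o\}$. This probability is decreasing in $w_a$. Its derivative in $w_b$ for $b\neq a$ is
\[
\pr(F\text{ separates }\{o,a,b\})-\pr(a\ncon o)\,\pr(b\ncon o),
\]
which is nonpositive by \eqref{eq:submod}. Identifying $g$ with $g'$ corresponds to $w=hf_x+hf_y\geq f_x$. Comparing with $w=f_x$, we get
\[
\pr_{G[x,y]}\bigl(a\con\{g,g'\}\mid g\ncon g'\bigr)\geq\frac{\E\bigl[f_x(T(a))\prod_{T\neq T(a)}(1+f_x(T))\bigr]}{\E\prod_T(1+f_x(T))}\geq\frac{t}{e}\geq\frac t3.
\]

Hence $Q=B\cup B'$, where $B$ is the set of $a\in Q$ with $\pr(a\con g'\mid g\ncon g')\geq t/6$, and $B'$ is defined in the same way with the hubs exchanged. One of these two sets carries at least half of the flux to $Q$. By \eqref{eq:flux} and \eqref{eq:mirror}, at least one of $\C(g,B)$ and $\C(g',B')$ is at least $(\psi(0)-1)/(2d2^d)$. In either case Proposition~\ref{prop:cond} completes the proof.
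\end{proof}

\subsection{Growing an ordered region}

We can now show that the dominant trees agree throughout a region of any size.

\begin{proposition}\label{prop:order}
Suppose that $\theta>0$. For every $\delta>0$ there exist $\eta\leq\delta$, $k$, $R$ and $n_0$ with the following property. If $n\geq n_0$ and $G$ is standard on $\Lambda_{7n}$, then there is a point $x\in\Lambda_{n_0}$ such that
\begin{equation}\label{eq:linked}
\avg_{z\in\Lambda_R}D(x,y+z)\leq\delta
\end{equation}
for every $y\in\Lambda_n$.
\end{proposition}

\begin{proof}
We may assume that $\delta\leq\theta^3/96$. We choose the constants in the following order.
\begin{itemize}
\item Take $h$ so large that the conclusion of Lemma~\ref{lem:reflect} with $t=\theta^3/32$ implies $\C_h\geq1+4d/\delta$.
\item Take $\eta\leq\delta$ so small that Lemma~\ref{lem:reflect} applies, $3C_h\sqrt\eta\leq1$, and $(d+7)\sqrt\eta/\theta\leq\delta/4$.
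\item Take $k$ from Lemma~\ref{lem:average}, and $R\geq k$ such that its first part holds for all $v\in\Lambda_{2k+1}$.
\item Take $L$ from Lemma~\ref{lem:spread} with $r=R+k$ and $\eps=\theta/2$, and put $\Delta=2L+2R$.
\item Put $\ell=3d\Delta+2R$, take $M$ from the second part of Lemma~\ref{lem:average}, and put $n_0=M+\ell$.
\end{itemize}
Let $z_0\in\Lambda_M$ be the point given by the second part of Lemma~\ref{lem:average}. By the first part, some $x\in\Lambda_R(z_0)$ has $D(x,x)\leq\eta$. For this $x$ we have
\begin{equation}\label{eq:base}
D(x,y)\leq\frac{5\eta+D(y,y)}{\theta}\qquad\text{for all }y\in\Lambda_{3d\Delta+R}(x).
\end{equation}
Call a point $y$ \emph{linked} if it satisfies \eqref{eq:linked}. Averaging \eqref{eq:base} and using $6\eta/\theta\leq\delta$, we see that every point of $\Lambda_{3d\Delta}(x)$ is linked. We will enlarge this box in three steps. In the first two, we assume that $G$ is standard on all the boxes that appear; this is checked in the third. Write
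\[
\varphi(a)=\E f_x(T(a))=\sum_of_x(o)\,\kappa(a,o).
\]

\medskip

\noindent\textbf{Step 1: from averages to single points.} We claim that $\varphi(a)\geq\theta^3/16$ if every point of $\Lambda_{2L}(a)$ is linked. Indeed, for each $y\in\Lambda_{2L}(a)$ there is a point $y'\in\Lambda_R(y)$ with $D(x,y')\leq1/2$. Then
\[
\sum_bf_{y'}(b)\varphi(b)=\E\sum_Tf_x(T)f_{y'}(T)\geq\frac{\theta^2}{8},
\]
so some $b\in\Lambda_{R+k}(y)$ has $\varphi(b)\geq\theta^2/8$. Apply Lemma~\ref{lem:spread} around $a$, with $S=\{a\}$. The measure $\pi$ has mass at least $\theta/2$ and does not depend on the target. Taking the target to be $o$ and averaging over $o$ with respect to $f_x$ gives
\[
\varphi(a)\geq\sum_y\pi(y)\max_{b\in\Lambda_{R+k}(y)}\varphi(b)\geq\frac{\theta^3}{16}.
\]

\medskip

\noindent\textbf{Step 2: reflection.} Let $U=x+\prod_{i=1}^d[-r_i,r_i]$, and suppose that every point of $U+\Lambda_\Delta$ is linked. Let $y=x+v$, where $\|v\|\leq2\min_ir_i$ and $|v_i|\leq r_i$ for all indices $i$ but at most one. We claim that $y$ is linked.

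Define $v'_i=0$ if $|v_i|\leq2k+1$, and otherwise let $v'_i$ be $v_i$ rounded towards zero to an even integer. Go from $y_0=x$ to $y_d=x+v'$ through points $y_1,\ldots,y_{d-1}$, changing one coordinate at a time and leaving the exceptional coordinate until last. Note that $\|y-y_d\|\leq2k+1$. Each nontrivial move has length $2j$ with $k<j\leq\min_ir_i$, and its midpoint lies in $U$. Among the quarter-faces common to the two cubes of radius $j$ at the ends of such a move, the one that points towards the centre of $U$ is contained in $U$.

Call $z\in\Lambda_R$ \emph{good} if
\[
D(y_l+z,y_l+z)\leq\sqrt\eta\quad(0\leq l\leq d)\qquad\text{and}\qquad D(y_d+z,y+z)\leq\sqrt\eta.
\]
By Lemma~\ref{lem:average} and Markov's inequality, the proportion of $z$ that are not good is at most $(d+2)\sqrt\eta\leq\delta/4$. Fix a good $z$. We show by induction on $l$ that
\begin{equation}\label{eq:chain}
D(x,y_l+z)\leq\frac{6\sqrt\eta}{\theta}+\frac{l\delta}{4d}.
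\end{equation}
The case $l=0$ follows from \eqref{eq:base}. Suppose that \eqref{eq:chain} holds for some $l<d$ and that $y_{l+1}\neq y_l$. In particular $D(x,y_l+z)\leq\delta$. When $x$ and $y_l+z$ have the same dominant tree, the measures $f_x$ and $f_{y_l+z}$ differ by at most $2\eta$ on every tree. So Step 1 gives, for every $a\in U+\Lambda_R$,
\[
\E f_{y_l+z}(T(a))\geq\varphi(a)-2\eta-\delta\geq\frac{\theta^3}{32}.
\]
Lemma~\ref{lem:reflect} therefore applies to the pair $y_l+z$, $y_{l+1}+z$. Together with Lemma~\ref{lem:hub}, it gives
\[
1+\frac{4d}{\delta}\leq\C_h(y_l+z,y_{l+1}+z)\leq\psi\bigl(D(y_l+z,y_{l+1}+z)\bigr)+1.
\]
Since $\psi(u)\leq1/u$, we get $D(y_l+z,y_{l+1}+z)\leq\delta/(4d)$. The triangle inequality completes the induction.

Thus $D(x,y+z)\leq7\sqrt\eta/\theta+\delta/4\leq\delta/2$ for every good $z$, and $y$ is linked.

\medskip

\noindent\textbf{Step 3: iteration.} Step 2 lets us replace a box of linked points centred at $x$ by a new one, in which one half-width is increased by $d\Delta$ and the others are decreased by $\Delta$. This is allowed provided that the largest new half-width is at most $2\min_ir_i$, where the $r_i$ are the old half-widths minus $\Delta$. Start from $\Lambda_r(x)$ with $r\geq3d\Delta$, and do this once in each direction. Throughout, the $r_i$ are at least $r-d\Delta$ and the half-widths are at most $r+d\Delta\leq2(r-d\Delta)$, so the proviso is met. We end with $\Lambda_{r+\Delta}(x)$.

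All the boxes used in passing from $r$ to $r+\Delta$ lie in $\Lambda_{3r}(x)$, which is contained in $\Lambda_{7n}$ as long as $r\leq2n$. We conclude that every point of $\Lambda_{2n}(x)\supseteq\Lambda_n$ is linked.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorems~\ref{thm:trees} and \ref{thm:gibbs}}

We prove the following finite-volume statement, in which $\theta$ may be zero or positive.

\begin{theorem}\label{thm:local}
Let $d\geq2$ and $\beta>0$. For every finite set $E_0$ of lattice edges and every $\zeta>0$ there exists $N$ such that, in any two networks that are standard on $\Lambda_N$, the laws of $F\cap E_0$ are within total variation distance $\zeta$.
\end{theorem}

\begin{proof}
Let $S$ be the set of endpoints of $E_0$, let $C=3^{|E_0|}m^{|S|}$, and let $\eps>0$. It suffices to find $L$ and $N$ such that in every network $G$ that is standard on $\Lambda_N$, the law of $F\cap E_0$ is within $(2C+1)\eps$ of its law in the wired box $\Lambda_{2L}$.

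Suppose first that $\theta=0$. Choose $L$ with $S\subseteq\Lambda_L$ and $|S|\theta_L\leq\eps$, and put $N=2L$. By subadditivity and \eqref{eq:theta}, $\kappa(S,\partial\Lambda_{2L})\leq\eps$. Now apply Lemma~\ref{lem:compare} with any vertex $g\notin\Lambda_{2L}$.

Suppose next that $\theta>0$. Choose $h$ with $\psi(0)\geq1+1/\eps$. Then choose $\delta$ so small that
\[
\psi(\delta)-3C_h\delta\geq1/\eps\qquad\text{and}\qquad2C_h\delta\leq\eps.
\]
Let $\eta,k,R,n_0$ be given by Proposition~\ref{prop:order}. Put $r=R+k$, and take $L$ from Lemma~\ref{lem:spread} with this $r$ and $\eps$, large enough that $S\subseteq\Lambda_L$. Fix a point $u$ with $\|u\|>n_0+2L+r+k$. For $N$ large enough, we may apply Proposition~\ref{prop:order} around $u$ with $n=\|u\|+2L$. It gives a point $x\in\Lambda_{n_0}(u)$ such that for each $y\in\Lambda_{2L}$, some $y'\in\Lambda_R(y)$ has $D(x,y')\leq\delta$. For such a point, Lemma~\ref{lem:hub} gives $\C_h(x,y')\geq1/\eps$.

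Consider the network $G[x]$, with hub $g$. By the choice of $u$, it is standard on $\Lambda_{2L+r}$. All the neighbours of the hub $g'$ at $y'$ lie in $\Lambda_r(y)$, so a forest that separates $\Lambda_r(y)\cup g'$ has no edge at $g'$. Therefore
\[
\C_{G[x]}(g,\Lambda_r(y))=\C_{G[x,y']}(g,\Lambda_r(y)\cup g')\geq\C_h(x,y')\geq1/\eps.
\]
Thus in $G[x]$ we have $\kappa(\Lambda_r(y),g)\geq1-\eps$ for every $y\in\Lambda_{2L}$, and Lemma~\ref{lem:spread} gives
\[
\kappa(S,g)\geq\kappa(S,\partial\Lambda_{2L})-2\eps.
\]
By Lemma~\ref{lem:compare}, the law of $F\cap E_0$ in $G[x]$ is within $2C\eps$ of the wired law. By the second part of Lemma~\ref{lem:hub}, it is also within $2C_h\delta\leq\eps$ of the law in $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gibbs}]
Gibbs measures exist by compactness. If $(H_i)$ exhausts $\Z^d$ and $N$ is fixed, then for all large $i$ the network $H_i/\phi$ is standard on $\Lambda_N$ for every $\phi$. By Theorem~\ref{thm:local}, any two Gibbs measures therefore have the same marginal on every finite set of edges.
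\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trees} and Corollary~\ref{cor:main}]
The unique Gibbs measure $\mu_\beta$ is the law of $F$ under any $\Q\in\mathcal M$, and so is translation invariant. For translation-invariant Gibbs measures, \cite[Theorem 1.1]{HH} gives at most one infinite tree when $d\in\{3,4\}$, and \cite[Theorem 1.4]{HH} states that every infinite tree is one-ended. This proves Theorem~\ref{thm:trees}.

Convergence along every exhaustion follows from Theorem~\ref{thm:local}. By Lemma~\ref{lem:density}, we have $\mu_\beta(0\in I)=\theta$, and $f_0(I)\to\theta$ in probability as $k\to\infty$. So $I$ is almost surely empty if $\theta=0$, and almost surely nonempty if $\theta>0$. Finally, Theorem~\ref{thm:local} shows that the arboreal gas on tori converges to $\mu_\beta$. For large $\beta$ this limit has an infinite tree by \cite{BCH}, so that $\theta>0$.
\end{proof}

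\subsection{Proof of Theorem~\ref{thm:giant}}

In both cases of the theorem, the network is standard on a box $\Lambda_{N'}$ that contains a proportion $1-o(1)$ of the lattice vertices. Let $\nu$ be the uniform probability measure on the lattice vertices.

If $\theta=0$, then \eqref{eq:theta} shows that for each fixed $n$, all but a proportion $o(1)$ of the pairs $a,b$ satisfy $\pr(a\con b)\leq\theta_n$. Hence $\E\sum_T\nu(T)^2\to0$, which proves the theorem in this case.

Suppose that $\theta>0$, and fix $\alpha\in(0,1/2)$ and $\delta>0$. Take $\eta,k,R$ from Proposition~\ref{prop:order}, and let $n=\lfloor\alpha N'/7\rfloor$ and $U=\Lambda_{N'-7n}$. When $N$ is large, the proposition provides for each $u\in U$ a point $x_u$ such that
\[
\avg_{z\in\Lambda_R}D(x_u,y+z)\leq\delta\qquad\text{for all }y\in\Lambda_n(u).
\]
If $\|u-u'\|\leq n$, taking $y=u$ gives $D(x_u,x_{u'})\leq2\delta$. Every $u\in U$ can be reached from $0$ in at most $8/\alpha$ such steps within $U$. Hence $\avg_{z\in\Lambda_R}D(x_0,u+z)\leq17\delta/\alpha$ for every $u\in U$.

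Let $T_*$ be the dominant tree at $x_0$, chosen arbitrarily if there is none. Let $\bar f$ be the average of $f_{u+z}$ over $u\in U$ and $z\in\Lambda_R$. By the definition of $D$,
\[
\E\,|\bar f(T_*)-\theta|\leq\delta+\frac{17\delta}{\alpha}\qquad\text{and}\qquad\E\max_{T\neq T_*}\bar f(T)\leq\delta+\frac{17\delta}{\alpha}.
\]
The total variation distance between $\bar f$ and $\nu$ is at most $d\alpha+o(1)$. The theorem follows by letting $N\to\infty$, then $\delta\to0$, and then $\alpha\to0$. \qed

\begin{thebibliography}{99}
\footnotesize

\bibitem{BCH} R.~Bauerschmidt, N.~Crawford, and T.~Helmuth. Percolation transition for random forests in $d\geq3$. \emph{Invent. Math.} 237, 2024. arXiv:2107.01878.

\bibitem{BCHS} R.~Bauerschmidt, N.~Crawford, T.~Helmuth, and A.~Swan. Random spanning forests and hyperbolic symmetry. \emph{Comm. Math. Phys.} 381, 2021.

\bibitem{BBC} F.~Bencs, M.~Borb\'enyi, and P.~Csikv\'ari. Random cluster model on locally tree-like graphs for all non-negative $q,w$. arXiv:2612.19358, 2026.

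\bibitem{BB} J.~Borcea and P.~Br\"and\'en. The Lee--Yang and P\'olya--Schur programs I: linear operators preserving stability. \emph{Invent. Math.} 177, 2009.

\bibitem{CJSSS} S.~Caracciolo, J.~L. Jacobsen, H.~Saleur, A.~D. Sokal, and A.~Sportiello. Fermionic field theory for trees and forests. \emph{Phys. Rev. Lett.} 93, 2004.

\bibitem{CR} R.~A. \c{C}i\c{c}eksiz and M.~Ravichandran. Negative correlations for forests and the $q<1$ random cluster model. arXiv:2610.00549, 2026.

\bibitem{Go} J.-B. Gou\'er\'e. On the proof of the Kozma--Nitzan conjecture. arXiv:2610.30063, 2026.

\bibitem{GM} G.~R. Grimmett and J.~M. Marstrand. The supercritical phase of percolation is well behaved. \emph{Proc. Roy. Soc. London Ser. A} 430, 1990.

\bibitem{GW} G.~R. Grimmett and S.~N. Winkler. Negative association in uniform forests and connected graphs. \emph{Random Structures Algorithms} 24, 2004.

\bibitem{HH} N.~Halberstam and T.~Hutchcroft. Uniqueness of the infinite tree in low-dimensional random forests. arXiv:2302.12224, 2023.

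\bibitem{KN} G.~Kozma and S.~Nitzan. A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. arXiv:2401.12397, 2024.

\bibitem{Pe} R.~Pemantle. Choosing a spanning tree for the integer lattice uniformly. \emph{Ann. Probab.} 19, 1991.

\bibitem{Pu} K.~Purbhoo. Negative correlation for spanning forests. arXiv:2612.21051, 2026.

\bibitem{SS} A.~D. Scott and A.~D. Sokal. The repulsive lattice gas, the independent-set polynomial, and the Lov\'asz local lemma. \emph{J. Stat. Phys.} 118, 2005.

\bibitem{Wa} D.~G. Wagner. Multivariate stable polynomials: theory and applications. \emph{Bull. Amer. Math. Soc.} 48, 2011.

\bibitem{Wi} D.~B. Wilson. Generating random spanning trees more quickly than the cover time. In \emph{Proceedings of the 28th ACM Symposium on the Theory of Computing}, 1996.

\end{thebibliography}

\end{document}
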